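# The Moser–Neumann problem for smooth ovals: C⁴ is stable, C³ is not

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all outer billiard orbits about a $C^4$ oval of positive curvature are bounded, and that a generic $C^3$ oval of positive curvature has an orbit tending to infinity. We also obtain $C^\infty$ strictly convex ovals, with curvature vanishing at one point only, that have such an orbit. The same method shows that a $C^2$-generic standard-like twist map has no essential invariant curve.

## 1. Introduction

An *oval* is a strictly convex planar body $K$ with $C^1$ boundary. The outer billiard map $T$ reflects an exterior point in the point where one of its two tangent lines, chosen by orientation, touches $K$. It is an area-preserving homeomorphism. Neumann and Moser asked whether its orbits are bounded. We say that an orbit *escapes* if $|T^nz|\to\infty$ as $n\to+\infty$.

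**Previous results.**

- All orbits are bounded if $\partial K$ is $C^6$ with positive curvature (Moser [10], Douady [3]).
- Unbounded orbits exist for irrational kites (Schwartz [13]) and the half-disc (Dolgopyat–Fayad [2]).
- Sorrentino [15], answering a question of Schwartz [14], recently found escaping orbits for $C^1$-generic centrally symmetric ovals. These ovals have purely singular radius-of-curvature measure, so they are not $C^2$. To my knowledge no $C^2$ example was known.

**New results.** Put $\mathbf n(x)=(\cos x,\sin x)$ and $\mathbf t=\mathbf n'$. Let $p$ be the support function of $K$, so that $\gamma=p\mathbf n+p'\mathbf t$ parametrises $\partial K$ by the normal angle. For $k\ge2$, the $C^k$ ovals of positive curvature correspond to the open set $\{p+p''>0\}$ in $C^k(\mathbb R/2\pi\mathbb Z)$.

**Theorem 1.** *If $\partial K$ is $C^4$ with positive curvature, all orbits are bounded.*

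**Theorem 2.** *The $C^3$ ovals of positive curvature that have an escaping orbit form a residual set.*

So, for an integer $k\ge2$, the Moser–Douady theorem holds in class $C^k$ **if and only if $k\ge4$**. Its curvature hypothesis cannot be replaced by strict convexity, even in class $C^\infty$.

**Theorem 3.** *Let $p_0$ be the support function of a $C^\infty$ oval whose curvature vanishes to infinite order at some point. For $f$ in a residual subset of a neighbourhood of $0$ in $C^\infty(\mathbb R/2\pi\mathbb Z)$, the function $p_0+f$ defines a $C^\infty$ oval with an escaping orbit. Its curvature vanishes at the same normal angles as that of the original oval.*

Herman [5] destroyed all invariant curves of the integrable twist map by $C^{2-\varepsilon}$-small perturbations; see [4] for a recent account. We reach $C^2$, without assuming near-integrability.

**Theorem 4.** *For a residual set of $C^2$ functions $\varphi$ of mean zero on the circle, the map $(x,y)\mapsto(x+y+\varphi(x),\,y+\varphi(x))$ has no essential invariant curve.*

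**Method.** The starting point is the treatment of discretised rotations by Reeve-Black and Vivaldi [12]. Near a resonance, a small iterate of the rescaled map follows a Hamiltonian flow. One then takes the first return to a strip one step wide and glues its sides. This gives a perturbed linear twist map, whose twist comes from the derivative of the period.

For outer billiards the resonance is at infinity, and this construction loses no derivatives. That yields Theorem 1. For Theorems 2 and 3 we place independent perturbations in thin strips and follow orbits until they return. The additional ingredients are credited where they are used.

## 2. Proof of Theorem 1

We use Herman's $C^3$ invariant curve theorem for rotation numbers of constant type, in the following form.

**Theorem (Herman [6]).** *An exact area-preserving $C^3$ embedding of $\mathbb R/\mathbb Z\times[-2,2]$ into $\mathbb R/\mathbb Z\times\mathbb R$ that is sufficiently $C^3$-close to $(\theta,\rho)\mapsto(\theta+\rho,\rho)$ has an invariant continuous graph.*

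Here *exact* means that the signed area between an essential loop and its image is zero.

**The limiting flow.** We have $Tz=2\gamma(y)-z$, where $z=\gamma(y)-r\mathbf t(y)$ with $r>0$. Put $w=hz$, where $h=1/N$ and $N$ is a large integer. Then $y$ solves $w\cdot\mathbf n(y)=hp(y)$. By the implicit function theorem, on any compact annulus about $0$ the map $T^2$ becomes
$$F(w)=w+hV_h(w),$$
where $V_h(w)$ is $C^3$ in $(w,h)$ up to $h=0$. For $w=-|w|\mathbf t(y)$, the limit field is
$$V(w)=V_0(w)=2\gamma(y+\pi)-2\gamma(y).$$

This field is homogeneous of degree $0$. It is divergence-free because $F$ preserves area, and nowhere radial because $V\cdot\mathbf n(y)<0$. Hence $\det(w,V(w))$ is a nonvanishing first integral, homogeneous of degree $1$. The orbits of the flow $\varphi^t$ of $V$ are therefore closed and homothetic.

Choose $w_0$ of period $1$. Then $\varphi^s(sw_0)=sw_0$ for $s>0$. So $D\varphi^1(w_0)$ fixes $V(w_0)$ and sends $w_0$ to $w_0-V(w_0)$.

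**The return map.** Let $G=F^N$. Since $Nh=1$, the chain rule and the discrete Gronwall inequality give, near $w_0$,
$$\|G-\varphi^1\|_{C^1}=O(h),\qquad \|G\|_{C^3}=O(1).$$
Use the coordinates $w=w_0+h(\theta V(w_0)-\rho w_0)$. They multiply derivatives of order $j$ by $h^{j-1}$. Along a subsequence of $N$ we obtain, in $C^3$ on compact sets,
$$F\to\sigma:(\theta,\rho)\mapsto(\theta+1,\rho),\qquad G(\theta,\rho)\to(\theta+\rho+a,\ \rho+b).$$
After translating $\rho$, assume $a=0$. We work in a fixed large box.

The map $F\sigma^{-1}$ has a generating function that differs from that of the identity by $o(1)$ in $C^4$. Cutting off this difference gives area-preserving maps $\Psi_0\to\mathrm{id}$ in $C^3$, equal to the identity near $\theta=0$ and to $F\sigma^{-1}$ near $\theta=1$. Put $\Psi=F^i\Psi_0\sigma^{-i}$ on $i\le\theta\le i+1$.

Then $\Psi$ preserves area, $\Psi\to\mathrm{id}$ in $C^3$, and $F\Psi=\Psi\sigma$. So $\tilde G=\Psi^{-1}G\Psi$ commutes with $\sigma$ and descends to the cylinder.

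**Exactness.** Let $\omega$ be a primitive of the area form. Since $T$ extends by the identity to $\partial K$, it preserves the area enclosed by a loop. Thus $F^*\omega-\omega=d\chi$ for some function $\chi$, and $G^*\omega-\omega=d\sum_{i<N}\chi\circ F^i$.

For an arc $c$ from $w$ to $Fw$, put $\mathcal I(c)=\int_c\omega-\chi(w)$. Telescoping gives $\mathcal I(Gc)=\mathcal I(c)$. By Stokes' theorem, $\mathcal I(c)-\mathcal I(c')$ is the signed area between the corresponding loops on the cylinder. Hence $\tilde G$ is exact, and so $b=0$.

**Barriers.** For large $N$ in the subsequence, Herman's theorem gives a $\tilde G$-invariant graph. Let $c$ be the $\Psi$-image of its part over $0\le\theta\le1$. There is $L$, independent of $N$, with $F^{\pm N}c\subset\bigcup_{|i|\le L}F^ic$. Therefore
$$\bigcup_{i\in\mathbb Z}F^ic=\bigcup_{|i|<N}F^ic .$$
This compact invariant set lies within $O(h)$ of the flow orbit of $w_0$ and contains a loop winding once around $0$.

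In the original plane, it is a compact $T^2$-invariant set that separates $K$ from infinity and has distance of order $N$ from $K$. The complementary component adjacent to $K$ is bounded and $T^2$-invariant. Letting $N\to\infty$ proves the theorem. ∎

## 3. Invariant circles and escape

Let $K$ be any oval. An exterior point $z$ is determined by the normal angles $(x,y)$ of its two tangent lines, where $\Delta=y-x\in(0,\pi)$. Let $D$ be this strip, taken modulo $(2\pi,2\pi)$ when appropriate, and put $D_\eta=\{\eta\le\Delta\le\pi-\eta\}$.

We have $z=\gamma(x)+r_+\mathbf t(x)=\gamma(y)-r_-\mathbf t(y)$, where
$$r_+=\frac{p(y)-p(x)\cos\Delta}{\sin\Delta}-p'(x)>0,\qquad r_-=\frac{p(x)-p(y)\cos\Delta}{\sin\Delta}+p'(y)>0 .$$
Differentiation gives $\partial_yr_+=r_-/\sin\Delta$ and $\partial_xr_-=-r_+/\sin\Delta$. The map is $T(x,y)=(y,Y(x,y))$, where $r_+(y,Y)=r_-(x,y)$. In particular, $Y$ is strictly decreasing in $x$.

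A *path* is a sequence whose steps $(x_i,x_{i+1})$ lie in $D$. Its *action* is $\mathcal A=\sum S(x_i,x_{i+1})$, where
$$S(x,y)=\frac{2p(x)p(y)-(p(x)^2+p(y)^2)\cos\Delta}{2\sin\Delta}.$$
One computes
$$2S_1=-r_+^2-(p^2-p'^2)(x),\qquad 2S_2=r_-^2+(p^2-p'^2)(y),\qquad \beta:=-S_{12}=\frac{r_+r_-}{\sin\Delta}.$$
So orbits are the critical paths. For a fixed path, the action depends only on the values $p(x_i)$, and at an interior index
$$\frac{\partial\mathcal A}{\partial p(x_i)}=r_-(x_{i-1},x_i)+r_+(x_i,x_{i+1})>0. \tag{1}$$

An *invariant circle* is the graph in $D$ of a lifted orientation-preserving circle homeomorphism $g$ with $T(x,gx)=(gx,g^2x)$. It lies in some $D_\eta$. Intersections and distances of angles are understood modulo $2\pi$. In Sections 3–5, constants $c,C>0$ may depend on $\eta$, but are uniform for $p$ in a small $C^1$-ball.

For an invariant circle in $D_\eta$ and $I=[x,x']$, the mean value theorem applied to the orbit equation gives
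$$c_1|g^{-1}I|+c_2|gI|=p'(x')-p'(x)+O(|I|),\qquad c\le c_1,c_2\le C. \tag{2}$$
By (2) and Arzelà–Ascoli, the ovals with an invariant circle in $D_\eta$ form a $C^1$-closed set of ovals.

The next lemma is a version of the Birkhoff–Mather instability theorem [9]; see also [15]. Since $T$ need not be differentiable, we give a proof using pseudographs, in the spirit of [7, 1].

**Lemma 5.** *An oval with no invariant circle has an escaping orbit.*

*Proof.* Consider nondecreasing left-continuous functions $f$ that commute with translation by $2\pi$, and whose graph $\{(f(y),y)\}$ lies in some $D_\eta$. The function $G(y)=Y(f(y),y)$ is left-continuous and jumps only downwards. Hence
$$f^*(w)=\min\{y:G(y)\ge w\}$$
belongs to the same class and satisfies $G(f^*(w))=w$. Its graph thus lies in the $T$-image of the graph of $f$.

Put $f_0(y)=y-\pi/2$ and $f_{n+1}=\min(f_n,f_n^*)$. Let $U_n=\{(x,y)\in D:x\ge f_n(y)\}$ and $U=\bigcup U_n$. These sets are *monotone*: with $(x,y)$ they contain every $(x',y')$ such that $x\le x'<y'\le y$. Also $TU_n\subset U_{n+1}$, because $Y$ decreases in $x$.

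Suppose that $U$ is bounded in the plane. Its closure $\bar U$ in $D$ is monotone, so it is the closure of its interior. Since $T\bar U\subset\bar U$, area preservation gives $T\bar U=\bar U$.

Write $\bar U=\{x\ge f(y)\}=\{y\le g(x)\}$ with $f,g$ nondecreasing. Invariance gives $g(y)=Y(f(y),y)$. A jump of $f$ would force a downward jump of $g$, so both functions are continuous. Then $g=f^{-1}$ defines an invariant circle, a contradiction.

So $U$ contains points $z_0$ with $|z_0|=\Lambda^2$ arbitrarily large. Along the orbit $z_i=(x_i,x_{i+1})$ we have $\big||z_{i+1}|-|z_i|\big|\le C$. Far from $K$, the defect $\pi-(x_{i+1}-x_i)$ is comparable to $1/|z_i|$. The defects accumulated before the orbit first enters $\{|z|<\Lambda\}$, if it ever does, therefore sum to at least $c\log\Lambda$.

Thus $x_{2i}\bmod2\pi$ makes a full turn in steps of size $O(1/\Lambda)$. The finitely many points involved lie in one $U_n$. By monotonicity, this $U_n$ contains $\{\Delta\le\pi-C/\Lambda\}$. Hence the closures $\Gamma_n$ of the graphs of the $f_n$ tend to infinity in the plane.

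Finally, the $\Gamma_n$ are compact and $\Gamma_{n+1}\subset\Gamma_n\cup T\Gamma_n$. A diagonal argument gives $w_n\in\Gamma_n$ with $w_{n+1}\in\{w_n,Tw_n\}$ for all $n$. The orbit of $w_0$ escapes. ∎

By Lemma 5 and Baire's theorem, Theorems 2 and 3 reduce to the following: *for each $\eta$, ovals with no invariant circle in $D_\eta$ are dense in the space considered.* We fix $\eta$ from now on.

## 4. Pinched intervals

Let $g$ be an invariant circle in $D_\eta$. Choose $u$ with $u'(x)=-S_1(x,gx)=S_2(g^{-1}x,x)$. The $C^1$ function $S(x,y)-u(y)+u(x)$ has zero gradient on the rectifiable graph of $g$, so it equals a constant $S_0$ there. Therefore
$$Q(x,y):=S(x,y)-u(y)+u(x)-S_0=\int_x^{g^{-1}y}\!\!\int_{gs}^{y}\beta(s,t)\,dt\,ds\ \ge0 .$$
The *cost* of a path is $\sum Q(x_i,x_{i+1})$. Orbits of $g$ cost nothing. A path of cost at most $\varepsilon$ minimises the action up to $\varepsilon$ among paths with the same length and endpoints.

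Consider two orbits of $g$ with differences $v_i>0$. If $\min(v_i,v_{i+1})\le\eta/2$, a jump from either orbit at time $i$ to the other at time $i+1$ is a step in $D_{\eta/2}$, and
$$\text{its cost is at most } Cv_iv_{i+1}. \tag{3}$$

Call an interval $B$ *$(\varepsilon,N)$-pinched* if there are integers $1\le m_\pm\le N$ and reals $a_\pm$ with the following property. Every $x\in B$ is the term $x_0$ of a path $(x_i)_{-m_-\le i\le m_+}$ from $a_-$ to $a_+$ that has cost at most $\varepsilon$, has steps in $D_{\eta/2}$, and satisfies $x_i\notin B$ for $i\ne0$.

Fix a smooth $\phi$ supported in $[-1,1]$ with $\sum_{s\in\mathbb Z}\phi(\cdot-s)=1$, and put $\delta_j=2\pi2^{-j}$. All bumps below are made $2\pi$-periodic. All events below are projections of Borel sets, hence measurable.

The next lemma combines Mather's use of localised bumps [8] with the isolation argument of Mulmuley, Vazirani and Vazirani [11].

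**Lemma 6.** *Let $p=p_*+A\sum_{s=0}^{2^j-1}\xi_s\phi(x/\delta_j-s)$, where $A>0$ and the $\xi_s$ are independent with densities at most $1$. Let $\varepsilon\le\eta/8$ and $k+2<2^j$. Consider the event that $p$ is an oval in our $C^1$-ball, and some invariant circle in $D_\eta$ has an $(\varepsilon,N)$-pinched interval of length at least $(k+2)\delta_j$. Its probability is at most*
$$C\delta_j^{-1}N^4\varepsilon^{-2}\,(C\varepsilon/A)^k .$$

*Proof.* The interval contains some $[s\delta_j,(s+k+1)\delta_j]$, and we may take $0\le s<2^j$. Record $s$, the integers $m_\pm$, and $\lfloor a_\pm/\varepsilon\rfloor$. There are at most $C\delta_j^{-1}N^4\varepsilon^{-2}$ records. Fix one, and fix all coefficients except $\xi_{s+1},\dots,\xi_{s+k}$.

Suppose that $p$ and $\tilde p$ both realise this record, and let $1\le l\le k$. Take the path $X$ for $p$ through $s\delta_j$, and the path $\tilde X$ for $\tilde p$ through $(s+l)\delta_j$. The difference $\tilde p-p$ vanishes on $X$. On $\tilde X$ it vanishes except at time $0$, where it equals $A(\tilde\xi_{s+l}-\xi_{s+l})$.

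The endpoints of the two paths agree to within $\varepsilon$, so near-minimality gives
$$\mathcal A_{\tilde p}(\tilde X)\le\mathcal A_{\tilde p}(X)+C\varepsilon=\mathcal A_p(X)+C\varepsilon\le\mathcal A_p(\tilde X)+2C\varepsilon .$$
By (1), $A(\tilde\xi_{s+l}-\xi_{s+l})\le C\varepsilon$. Exchanging $p$ and $\tilde p$, we see that each free coefficient is confined to an interval of length $C\varepsilon/A$. Now apply Fubini's theorem. ∎

## 5. Proof of Theorem 3

Let $\vartheta(s)$ and $\kappa(s)=\vartheta'(s)$ be the normal angle and curvature of the given oval as functions of arclength. The curve $\gamma(\vartheta(s))$ associated with $p_0+f$ has velocity
$$\big(1+\kappa\,(f+f'')(\vartheta)\big)\,\mathbf t(\vartheta).$$
On the open set of $f$ where the scalar factor is positive, it bounds a $C^\infty$ oval whose curvature is $\kappa$ divided by that factor. Each such oval again satisfies the hypothesis. So it suffices to approximate $f=0$ in $C^{m-1}$ for each $m\ge3$.

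Put $\delta=\delta_j$ with $j$ large, and take $f=\delta^m\sum_s\xi_s\phi(x/\delta-s)$ with the $\xi_s$ independent and uniform on $[0,1]$. Then $\|f\|_{C^{m-1}}\to0$ as $j\to\infty$. Suppose that $p=p_0+f$ has an invariant circle $g$ in $D_\eta$.

Let $I$ be the closed interval of normal angles of an arc of length $\sqrt\delta$ of the original oval, starting at the flat point. By flatness, $|I|\le\delta^{m+2}$, whereas $p'$ increases by $\sqrt\delta+O(|I|)$ across $I$. By (2), either $gI$ or $g^{-1}I$ has length at least $c\sqrt\delta$. The cases are symmetric, so assume the first. Note that $gI\cap I=\emptyset$.

Cut $I$ at the first backward returns of its two endpoints, if they exist. One of the at most three resulting open intervals, $I'$, has $|gI'|\ge c\sqrt\delta/3$. Put $N=\lceil\delta^{-m-2}\rceil$.

- If $g^lI'$ first meets $I$ at a positive time $l\le N$, then $l\ge2$ and $g^lI'\subset I$. Otherwise $I'$ would contain a cut point.
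- If there is no such time, then $I',gI',\dots,g^NI'$ are disjoint. Choose $2\le l\le N$ with $|g^lI'|\le C/N$.

In both cases $I'$ and $g^lI'$ have length $O(\delta^{m+2})$, and $B=gI'$ is disjoint from $I',g^2I',\dots,g^lI'$. Fix one orbit through $B$. Every other orbit through $B$ can be joined to it by a jump (3) at each end. Hence $B$ is $(\delta^{m+1},N)$-pinched.

By Lemma 6 with $A=\delta^m$ and $k=6m+12$, this has probability $O(\delta)$. So some choice of $f$ leaves no invariant circle in $D_\eta$. ∎

## 6. Proof of Theorem 2

### 6.1 A random oval

Fix $p_0\in C^3$ with $p_0+p_0''>0$. Put $\phi_\nu(t)=t^\nu\phi(t)$ and
$$p=p_0+\sum_{j\ge j_0}j^{-3}\delta_j^3\sum_{s=0}^{2^j-1}\sum_{\nu=0}^2\xi_{j,s,\nu}\,\phi_\nu(x/\delta_j-s),$$
with independent standard Gaussian coefficients.

Let $\Omega_L$ be the event that $|\xi_{j,s,\nu}|\le Lj$ for all indices. On $\Omega_L$ we have $\|p-p_0\|_{C^3}\le CL/j_0$. We use only $L=1$ and one absolute constant $L$ arising below. Take $j_0$ so large that $\mathbb P(\Omega_1)>0$ and $p$ is a positively curved oval close to $p_0$ on $\Omega_L$. It suffices to prove:

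> Almost surely on $\Omega_1$, there is no invariant circle in $D_\eta$.

Constants are now uniform on $\Omega_L$. By (2), $g$ and $g^{-1}$ are uniformly Lipschitz. Fix $M=4\cdot10^5$.

**Lemma 7.** *Almost surely on $\Omega_1$, for all large $n$, no invariant circle in $D_\eta$ has a $(\delta^3n^{-1/50},3n)$-pinched interval of length $\delta\in[n^{-M},n^{-1/2}]$.*

*Proof.* Use the level $j$ with $(k+2)\delta_j\le\delta<2(k+2)\delta_j$, and condition on all coefficients except the $\xi_{j,s,0}$. For each of the $O(\log n)$ relevant levels, Lemma 6 bounds the probability by $C_kn^{7M+4}(n^{-1/50}\log^3n)^k$. Fix $k$ large and apply Borel–Cantelli. ∎

### 6.2 The second variation

Along an orbit $x_i=g^ix$, put $\Delta_i=x_{i+1}-x_i$ and $r_i=r_+(x_i,x_{i+1})$. The Hessian of the action is
$$H(\zeta)=\sum\alpha_i\zeta_i^2-2\sum\beta_i\zeta_i\zeta_{i+1},$$
where
$$\alpha_i=2r_i(p+p'')(x_i)-r_i^2(\cot\Delta_{i-1}+\cot\Delta_i),\qquad\beta_i=\frac{r_ir_{i+1}}{\sin\Delta_i}. \tag{4}$$

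Put $(\mathcal L\zeta)_i=\alpha_i\zeta_i-\beta_{i-1}\zeta_{i-1}-\beta_i\zeta_{i+1}$. The difference $v$ between a nearby orbit of $g$ and this one satisfies $(\mathcal Lv)_i=O(v_i^2)$.

For almost every $x$, all the derivatives $J_i=(g^i)'(x)$ exist. They are positive and satisfy $J_{i\pm1}\le CJ_i$ and $\mathcal LJ=0$. For finitely supported $\chi$ this gives
$$H(\chi J)=\sum\beta_iJ_iJ_{i+1}(\chi_{i+1}-\chi_i)^2\ge0. \tag{5}$$
The *resistance* between times $l<m$ is $\sum_{l\le i<m}(\beta_iJ_iJ_{i+1})^{-1}$.

**Lemma 8.** *Let two orbits of $g$ have differences $0<v_i\le\eta/4$ for $l\le i\le m$. There are paths lying between them, from either orbit at time $l$ to the other at time $m$, of cost at most*
$$C\Big(\sum_{l\le i<m}\frac1{v_iv_{i+1}}\Big)^{-1}+C\sum_{l\le i\le m}v_i^3 .$$

*Proof.* Let $X$ be the lower orbit, and let $\chi$ increase from $\chi_l=0$ to $\chi_m=1$. Since the terms in $u$ cancel, the costs of $X+\chi v$ and $X+(1-\chi)v$ sum to
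$$\mathcal A(X+\chi v)+\mathcal A(X+(1-\chi)v)-\mathcal A(X)-\mathcal A(X+v).$$
By Taylor's formula, this equals
$$\sum\beta_iv_iv_{i+1}(\chi_{i+1}-\chi_i)^2-\sum\chi_i(1-\chi_i)v_i(\mathcal Lv)_i+O\Big(\sum v_i^3\Big).$$
The middle term is $O(\sum v_i^3)$. Take $\chi_{i+1}-\chi_i$ proportional to $1/(v_iv_{i+1})$. Both costs are nonnegative, so each obeys the bound. ∎

### 6.3 Isolated times

A *segment* is the restriction of an orbit on an invariant circle in $D_\eta$ to at most $3n+1$ consecutive times. It is *tame* if all the $J_i$ exist and $n^{-M}\le J_i\le n^M$ on the segment. A time $i$ is *$d$-isolated* if $x_i$ has distance at least $d$ from all other terms of the segment.

**Lemma 9.** *Almost surely on $\Omega_1$, for all large $n$, no tame segment has either of the following.*

(i) *At least $n^{2e/3+0.001}$ times that are $n^{-e}$-isolated, where $e=1.1$ or $e=1.49$.*

(ii) *Times $i_0<\dots<i_{480}$ that are $n^{-16}$-isolated, satisfy $J_{i_a}\ge n^{-12}$, and have resistance at least $n^{M/5}$ between consecutive ones.*

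The proof uses an eigenvalue-shifting argument in the manner of Wegner [16]. Discretising the dynamics lets us vary the Hessian without moving the orbit.

*Proof.* **Step 1: discretisation.** Let $\tau$ be the number of the form $\delta_j$ in $(n^{-20M}/2,n^{-20M}]$. Circumscribe about $K$ the polygon with normal angles in $\tau\mathbb Z$. Its vertex $P_v$ between the normals $v$ and $v+\tau$ is determined by $p(v)$ and $p(v+\tau)$.

The polygonal orbit of a point $z_0$ is defined by $z_{i+1}=2P_{\hat x_i}-z_i$, where $\hat x_i\in\tau\mathbb Z$ satisfies
$$P_{\hat x_i}-z_i=\hat r_i\,\mathbf t(y)\quad\text{for some }\hat r_i>0\text{ and }y\in[\hat x_i,\hat x_i+\tau). \tag{6}$$
On $\Omega_L$, convexity makes the itinerary $(\hat x_i)$ unique modulo $2\pi$. On $D_{\eta/2}$, the polygonal map differs from $T$ by $O(\tau)$, and $T$ is bounded in $C^2$.

Along a tame segment, every solution of $\mathcal L\zeta=0$ has the form $J_i(a+bR_i)$, where $R_i$ is the accumulated resistance. Hence the derivatives of the iterates of $T$ between times of the segment have norm $O(n^{4M+1})$.

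Start a polygonal orbit at a point of $\tau\mathbb Z^2$ nearest to the initial point of the segment. The errors obey $E_{i+1}=DT\,E_i+O(\tau+|E_i|^2)$. Induction gives $|E_i|\le Cn^{4M+2}\tau$, and therefore
$$|\hat x_i-x_i|+|\hat r_i-r_i|\le n^{-15M}.$$
There are $O(n^{40M+1})$ choices of starting point and length.

Define $\hat H$ by putting $\hat x_i,\hat r_i$ in (4) and adding $n^{-14M}\sum\zeta_i^2$. For $\zeta$ supported in the interior of the segment,
$$0\le H(\zeta)\le\hat H(\zeta)\le H(\zeta)+2n^{-14M}\sum\zeta_i^2. \tag{7}$$

**Step 2: a probability bound.** Let $e\in\{1.1,1.49,16\}$, and choose $j$ with $n^{-e}/20<\delta_j\le n^{-e}/10$. Call a time $i$ *marked* if $\hat x_i$ is at least $8\delta_j$ from all other terms of the itinerary. Every $n^{-e}$-isolated time is marked.

A *window* $W$ is an interval of interior times containing a marked time. Put
$$\lambda(W)=\inf\Big\{\hat H(\zeta):\ \operatorname{supp}\zeta\subset W,\ \sum_{i\text{ marked}}\hat r_i\zeta_i^2=1\Big\}.$$
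Fix a starting point, a length, and a rule assigning to an itinerary $k$ disjoint windows with at most $\ell$ marked times each. Itineraries to which the rule does not apply are discarded. We claim
$$\mathbb P\big(\Omega_1\text{ holds and }0\le\lambda(W)\le\varepsilon\text{ for all }k\text{ windows}\big)\le\big(C\varepsilon\sqrt\ell\,n^e\log^3n\big)^k. \tag{8}$$

Fix an itinerary, and let $E$ be the event (6) for it. For a marked time $i$, put
$$q_i(x)=j^{-3}\delta_j(x-\hat x_i)(x-\hat x_i-\tau)\sum_{|s\delta_j-\hat x_i|\le2\delta_j}\phi(x/\delta_j-s).$$
The last sum equals $1$ within $\delta_j$ of $\hat x_i$ and vanishes beyond distance $3\delta_j$.

Add $t\sum q_i$ to $p$, summing over the marked times of one window $W$. This moves none of the visited vertices, so it preserves $E$ and all the $\hat r_i$. By (4), it adds exactly $4tj^{-3}\delta_j$ to $\lambda(W)$ and does not affect the other windows.

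This operation translates the level-$j$ coefficients by $t\mathbf u_W$. If $W$ has $m$ marked times, then $\mathbf u_W$ has at most $15m$ nonzero entries, all bounded by an absolute constant, and $\sqrt m\le|\mathbf u_W|\le C\sqrt m$. The $k$ vectors $\mathbf u_W$ have disjoint supports.

Condition on the component of $\xi$ orthogonal to these vectors. This decides $E$ and leaves $k$ independent standard Gaussian coordinates. The event in (8) confines each coordinate to an interval of length $C\varepsilon\sqrt\ell\,j^3/\delta_j$.

Suppose a fibre meets $\Omega_1$. Moving its $k$ coordinates from such a point to any values in $[-1,1]$ changes each level-$j$ coefficient by $O(j)$, with an absolute constant. So, for an absolute $L$, the event $\Omega_L$ has conditional probability at least $2^{-k}$ on this fibre.

The itinerary therefore contributes at most $(C\varepsilon\sqrt\ell\,j^3/\delta_j)^k\,\mathbb P(E\cap\Omega_L)$. The events $E\cap\Omega_L$ for different itineraries are disjoint. Summing proves (8).

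**Step 3: case (i).** Put $\ell=\lfloor n^{2e/3+0.0005}\rfloor$ and $k=10^5M$. Take the windows spanned by the first $\ell$ interior marked times, the next $\ell$, and so on.

By tameness, each window has $m\ge c\ell/\log n$ marked times $t_1<\dots<t_m$ at which $J$ lies in a single interval $[\mu,2\mu]$. Define $\chi(t_a)=\min(a-1,m-a)$, letting $\chi$ change only on the steps from $t_a$ to $t_a+1$ with $a<m$.

By (5), $H(\chi J)\le C\mu^2m$, while the sum of $(\chi_iJ_i)^2$ over marked times is at least $c\mu^2m^3$. The error term in (7) contributes $O(n^{1-10M})$ to the quotient. Thus $0\le\lambda(W)\le C\ell^{-2}\log^2n$.

By (8), this has probability at most $(n^{-0.0007})^k=n^{-70M}$ for large $n$.

**Step 4: case (ii).** Use the $240$ windows $(i_{2a-2},i_{2a})$. There are $O(n^{241})$ choices of them. In each, let $\chi$ be $1$ at $i_{2a-1}$ and $0$ at both ends, interpolating linearly in the resistance. Then (5) and (7) give $0\le\lambda(W)\le Cn^{24-M/5}$.

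By (8) with $e=16$ and $\ell=3n$, each choice has probability at most $n^{240(41-M/5)}=n^{9840-48M}$.

In both cases the total probability, over all choices, is $O(n^{-2})$. Borel–Cantelli finishes the proof. ∎

From now on, fix $p\in\Omega_1$ satisfying Lemmas 7 and 9, and suppose it has an invariant circle $g$ in $D_\eta$. A *tower* is a family of pairwise disjoint intervals $I_i=g^iI_0$, $0\le i\le3n$. We now remove the tameness assumption.

**Lemma 10.** *Let $n$ be large, $(I_i)$ a tower, $B\subset I_0$ an interval, and $e\in\{1.1,1.49\}$. There are at most $3n^{2e/3+0.001}$ times $i$ at which*
$$|g^iB|\ge n^{-2}\quad\text{and}\quad\operatorname{dist}(g^iB,\partial I_i)\ge n^{-e}.$$

*Proof.* Suppose there are more. Move the origin of time to their median, replacing $B$ by its image. Every orbit through $B$ then has at least $n^{2e/3+0.001}$ times that are $n^{-e}$-isolated in each of the forward and backward parts of the tower.

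Choose $x$ in the left half of $B$ such that all the $J_i$ exist and, for every time $i$ of the tower:

- **(a)** $g^i(x+\delta)-g^ix\le n^4\delta$ for $0<\delta\le1$, and hence $J_i\le n^4$;
- **(b)** if $J_i\ge n^{-12}$, then $\operatorname{dist}(g^ix,\partial I_i)\ge n^{-16}$.

For each $i$, condition (a) fails on a set of measure $O(n^{-4})$ by the Hardy–Littlewood maximal inequality. The same holds for (b), by change of variables. Since $|B|\ge n^{-2}$, such an $x$ exists.

Let $\delta=n^{-t}$, where $t=10^5+100s$ and $s\in\{0,\dots,999\}$. Put $v_i=g^i(x+\delta)-g^ix$, and let $R_i$ be the resistance between $0$ and $i$.

*Claim. In each direction of time, at least one of the following holds within the tower.*

- (α) Some step has $v_iv_{i+1}\le C\delta^3n^{-2}$.
- (β) Some time has $J_i\ge n^{-12}$ and $n^{-20}\le\delta R_i\le n^{20}$.

The directions are symmetric, so consider the forward one and assume that (β) fails. For $i\ge1$ we have $R_{i+1}\le CR_i$ and $R_i\ge cJ_i^{-2}$. By Lemma 9(i), the forward segment is not tame. So some $J_i<n^{-M}\le\delta^2$, and there $R_i\ge c\delta^{-4}$.

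Let $i_1$ be the first time with $\delta R_i\ge n^{-20}$. Let $i_2$ be the first time $i\ge i_1$ with $J_i\ge n^{-12}$ or $J_i<\delta^2$. In either case,
$$\delta R_{i_2}>n^{20},\qquad \delta J_{i_2}R_{i_2}\ge n^8. \tag{9}$$

The Wronskian $w_i=\beta_i(J_iv_{i+1}-J_{i+1}v_i)$ satisfies
$$\frac{v_{i+1}}{J_{i+1}}-\frac{v_i}{J_i}=w_i(R_{i+1}-R_i),\qquad |w_i-w_{i-1}|=J_i|(\mathcal Lv)_i|\le Cn^8\delta^2J_i .$$
Its total variation is $O(n^{13}\delta^2)$, and its variation on $[i_1,i_2)$ is $O(n^{-3}\delta^2)$. Since $\delta R_{i_1}\le Cn^{-20}$, summation gives
$$v_i/J_i=w_{i_1}R_i+O(\delta)+O(n^{-3}\delta^2R_i),\qquad i_1\le i\le i_2. \tag{10}$$
Taking $i=i_2$ and using (a) and (9), we find $w_{i_1}=O(n^{-3}\delta^2)$.

Let $i_3\le i_2$ be the first time with $\delta R_i\ge n^3$. By (10), $v_i\le C\delta J_i$ on $[i_1,i_3]$. Some step in this range has resistance at least $cn^2/\delta$, so $J_iJ_{i+1}\le C\delta n^{-2}$ there. This gives (α) and proves the claim.

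If (α) held in both directions, then by (3) the interval $[x,x+\delta]$ would contradict Lemma 7. So, in one of the two directions, (β) holds for at least $500$ values of $t$.

The corresponding times have $n^{t-20}\le R_i\le n^{t+20}$. They are therefore distinct, with resistance at least $n^{M/5}$ between consecutive ones. By (b), they are $n^{-16}$-isolated. Between time $0$ and the farthest of them we have $J_i\ge cR_i^{-1/2}\ge n^{-M}$, so that segment is tame. This contradicts Lemma 9(ii). ∎

### 6.4 Conclusion

By Poincaré's classification, either $g$ has an interval with pairwise disjoint iterates, or it is conjugate to a rotation.

**Case 1: an interval with disjoint iterates.** Take a subinterval of length $\delta=n^{-1/2}$. Within $n$ steps in each direction, two consecutive images have length $O(1/n)$. By (3), the subinterval is $(Cn^{-2},3n)$-pinched. This contradicts Lemma 7.

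**Case 2: a rational rotation.** Say $g^q=\mathrm{id}+2\pi m$. Since $Q\ge0$, every orbit of $g$ minimises the action among paths with $x_q=x_0+2\pi m$. For large $j$, the orbit of $0$ meets $(-\delta_j,\delta_j)$ only at $0$, and some other orbit avoids this interval.

For fixed $q,m,j$, this event has probability zero. Indeed, suppose it holds for $p$ and $\tilde p$ that differ only in that $\xi_{j,0,0}<\tilde\xi_{j,0,0}$. Let $X$ be an avoiding orbit for $p$, and $\tilde X$ the orbit of $0$ for $\tilde p$. By (1),
$$\mathcal A_{\tilde p}(\tilde X)\le\mathcal A_{\tilde p}(X)=\mathcal A_p(X)\le\mathcal A_p(\tilde X)<\mathcal A_{\tilde p}(\tilde X),$$
which is absurd. We discard these countably many null events.

**Case 3: an irrational rotation.** Write $g(h(t))=h(t+\omega)$. Let $q$ be a large continued-fraction denominator of $\omega/2\pi$, and put $n=\lfloor(q-1)/3\rfloor$.

The points $i\omega$, $0\le i<q$, are more than $\pi/q$ apart. So each $I_0=h([t,t+\pi/q])$ generates a tower. The average of $|I_i|$ over $t$ is $\pi/q$, so we can choose $t$ with
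$$\sum_{n\le i\le2n}|I_i|\ge1. \tag{11}$$

Lemma 10 has the following consequence.

> (∗) Take $b$ non-overlapping subintervals of $I_0$. Outside a set of at most $3bn^{2e/3+0.001}$ times, their images, with at most two exceptions, have total length at most $2n^{-e}+bn^{-2}$.

Indeed, at the remaining times each image is shorter than $n^{-2}$ or meets the $n^{-e}$-neighbourhood of an end of $I_i$. Of the images meeting one such neighbourhood, all but at most one lie inside it.

For $B\subset I_0$, define its *mass* as $\sum_{i=0}^{3n}|g^iB|$. The mass of $I_0$ is at most $2\pi$.

*Step A. Some interval $B\subset I_0$ has mass $O(n^{-0.1})$ and satisfies $|g^sB|\ge1/(5n)$ for some $s\in[n,2n]$.*

Put $b=\lfloor n^{0.1}\rfloor$. If $|I_s|\ge b/n$ for some $s\in[n,2n]$, cut $I_s$ into $b$ equal parts and take the preimage of least mass.

Otherwise (11) gives at least $n/(3b)$ times $s\in[n,2n]$ with $|I_s|\ge1/(2n)$. Cut $I_0$ into $b$ parts of equal mass and apply (∗) with $e=1.1$. There are only $O(n^{0.84})$ exceptional times, so one of these $s$ is not exceptional. At that time two parts cover $I_s$ up to length $o(1/n)$, and one of them is the required $B$.

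*Step B. The interval $g^sB$ contains a pinched interval.*

Choose $100$ non-overlapping subintervals of $g^sB$, each of length $\delta=1/(500n)$. Apply (∗) with $e=1.49$, which has $o(n)$ exceptional times. One of the subintervals has images longer than $3n^{-1.49}$ at no more than $n/20$ times in $[s-n,s+n]$. Let $d_i$ be its length at time $i$.

Cut $(s,s+n]$ into blocks of $m=\lfloor n^{0.05}\rfloor$ consecutive times. In at least $n/(2m)$ blocks, $d_i\le3n^{-1.49}$ for at least half of the times. By the mass bound, one of these blocks has $\sum d_i\le Cn^{-1.05}$.

In that block, Lemma 8 joins any orbit through the subinterval to the orbit of its left endpoint, at cost at most
$$C\,n^{-2.98}/m+Cn^{-3.15}=O(n^{-3.03}).$$
The same argument applies to $[s-n,s)$. The resulting paths stay in the tower, so the subinterval is $(Cn^{-3.03},3n)$-pinched. Since $\delta^3n^{-1/50}=500^{-3}n^{-3.02}$, this contradicts Lemma 7 for large $n$.

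All three cases are excluded almost surely on $\Omega_1$. This proves Theorem 2. ∎

## 7. Proof of Theorem 4

Write $\varphi=p'$ with $p\in C^3$. The map has generating function $S(x,y)=\frac12(y-x)^2+p(x)$. By Birkhoff's theorem [5, Chapter I], an essential invariant curve of a $C^1$ area-preserving twist map is a Lipschitz graph. It therefore gives an invariant circle in our sense.

Repeat Sections 4 and 6 with $D=\mathbb R^2$ and $D_\eta=\{|y-x|\le1/\eta\}$, for small $\eta$. The outer billiard entered only through (1), (2), (4) and the discretisation. These change as follows.

- The derivative in (1) equals $1$.
- Relation (2) follows from $g+g^{-1}=2\,\mathrm{id}+p'$.
- In (4), $\alpha_i=2+p''(x_i)$ and $\beta_i=1$.
- In Lemma 9, replace the polygonal map by the round-off map
$$\hat x_{i+1}=2\hat x_i-\hat x_{i-1}+\tau\lfloor p'(\hat x_i)/\tau\rfloor$$
on $(\tau\mathbb Z)^2$. Take $\hat r_i=1$, and use $(x-\hat x_i)^2$ as the quadratic factor of $q_i$. Adding $t\sum q_i$ then preserves the itinerary and shifts $\lambda(W)$ by $2tj^{-3}\delta_j$.

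Thus, for each $\eta$, the functions with no invariant circle in $D_\eta$ form an open dense set. Baire's theorem finishes the proof. ∎

We leave open the Hölder classes strictly between $C^3$ and $C^4$, and the case of real-analytic ovals with a point of zero curvature.
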